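# Proportional fairness is insensitive in heavy traffic: general file sizes, arbitrary topologies and mobile users

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the heavy-traffic diffusion limit for weighted proportionally fair bandwidth-sharing networks, assuming only that file sizes have a finite second moment. The topology is arbitrary, and users may move between processor-sharing cells as in the model of Borst and Simatos. The stationary numbers of users converge, together with all their moments. For equal weights the limit is explicit and depends on the file sizes only through their means. This settles the insensitivity question raised by Kang, Kelly, Lee and Williams for all distributions of finite variance. For immobile users whose file sizes have only a finite mean, we prove stability and a distribution-free bound on congestion.

## 1. Introduction

Flow-level models of data networks are useful to the extent that their predictions do not depend on the file size distribution, which in practice is far from exponential. A single processor-sharing queue has this insensitivity property exactly. Networks generally do not. The question is whether they recover it in heavy traffic.

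**Previous results.** Borst and Simatos [2] studied users who move between processor-sharing cells. For exponential sizes they obtained the diffusion limit and the limits of the stationary law and of the sojourn time.

For the bandwidth-sharing networks of Massoulié and Roberts [13] under proportional fairness, the following was known.

* Kang, Kelly, Lee and Williams [8] proved a diffusion limit with a product-form invariant law. They assumed exponential sizes, or finite mixtures of exponentials, and a local traffic condition. They left general sizes open.
* Ye and Yao [21] weakened the local traffic condition to linear independence of the bottleneck constraints. They allow general sizes, but serve each route first-come-first-served. Shah, Tsitsiklis and Zhong [15] proved convergence of the stationary laws for exponential sizes.
* The best results to date are those of Vlasiou, Zhang and Zwart [18] for the diffusion limit, and of Wang, Maguluri, Srikant and Ying [19] for the steady state. Both require a class of phase-type distributions and linearly independent bottlenecks. Without linear independence the product form can fail [9].
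* For general sizes, the fluid limit was obtained in [7], and its long-time behaviour in [14, 4, 5]. For a single processor-sharing queue the diffusion limit is due to Gromoll [6]. Lambert, Simatos and Zwart [11] reduced the assumption to two moments when arrivals are Poisson.

Phase-type laws are dense, but this does not settle the general case, since one would have to exchange the approximation with the heavy-traffic limit.

**What is new.** Theorems 1 and 2 remove both the phase-type and the rank assumptions. They require no density, hazard rate condition or moment beyond the second, and they allow mobile users. In particular they extend the three limit theorems of [2] to general sizes. Theorem 3 gives a partial result for infinite variance.

**Method.** We follow the state space collapse strategy of Bramson [3] and Williams [20]. As in [10, 5], we compare a Lyapunov function with its minimum given the workload. We also use the classical attained-service time change for processor sharing (see [11]). Three further ingredients make the general case tractable.

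1. Our Lyapunov functional depends on the past of the prices, in the style of those used for Volterra equations. It applies directly to the stochastic network, so no fluid model is needed.
2. Mobility is averaged out using the near-orthogonality of the users' trajectories.
3. A downward induction over scales gives tail bounds that are uniform in time.

## 2. Model and results

### The network

There are finitely many *links* $l$, with capacities $c_l>0$, and finitely many *zones* $r$, with weights $\kappa_r>0$. A unit of bandwidth given to zone $r$ consumes $A_{lr}\ge0$ units of link $l$. We assume only that $A$ has no zero column.

If zone $r$ contains $n_r$ users, the bandwidth vector $\Lambda=\Lambda(n)$ maximizes $\sum_{r:n_r>0}\kappa_rn_r\log\Lambda_r$ subject to $A\Lambda\le c$, with $\Lambda_r=0$ when $n_r=0$. For each $n$ fix a vector $p=p(n)\ge0$ of Lagrange multipliers, called prices. Then
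$$n_r=\Lambda_rq_r,\quad\text{where } q_r=(A^{\mathsf T}p)_r/\kappa_r,\qquad\text{and}\qquad p\cdot(c-A\Lambda)=0. \tag{1}$$
Hence $c\cdot p=\kappa\cdot n$. Writing $|\cdot|$ for the $\ell^1$ norm, there is a constant $C_1$ such that
$$n_r/C_1\le q_r\le C_1|n|,\qquad |p|\le C_1|n|. \tag{2}$$

Zone $r$ consists of $K_r$ *cells*. Cell $k$ receives a fixed fraction $\mu_{rk}\ge0$ of $\Lambda_r$, where $\sum_k\mu_{rk}=1$. Each of its $x_{rk}$ users is served at rate $\Lambda_r\mu_{rk}/x_{rk}$. The share of an empty cell is wasted.

Users arrive in zone $r$ as a Poisson process, with i.i.d. entry cells and i.i.d. sizes distributed as $S_r>0$. Each moves among the cells of its zone as an irreducible continuous-time Markov chain with stationary law $\pi_r$. It leaves when the service it has received equals its size. All these primitives are independent.

One zone and one link give the network of [2]. One cell per zone gives the bandwidth-sharing network of [13, 8], with zones as routes.

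Let $Z_r(t,z)$ be the number of users in zone $r$ whose residual size exceeds $z$. Let $W_r(t)=\int_0^\infty Z_r(t,z)\,dz$ be the workload.

The network regenerates when it empties, and each cycle starts with an exponential idle period. Call it *stable* if the mean cycle length is finite. Equivalently, the expected fraction of $[0,t]$ spent empty does not tend to zero. A stable network has a unique stationary regime, to which the time-shifted process converges in total variation [1, Chapters VI–VII].

### Heavy traffic

The arrival rates $\lambda_r^\varepsilon$ tend to $\lambda_r>0$ as $\varepsilon\to0$, and all other data are fixed. Except in Theorem 3, we assume $\mathbb ES_r^2<\infty$. Put
$$g_r(z)=\lambda_r\mathbb P(S_r>z),\quad G_r(z)=\int_z^\infty g_r,\quad \rho_r=G_r(0),\quad D_r=\int_0^\infty G_r=\tfrac12\lambda_r\mathbb ES_r^2,$$
and $\rho_r^\varepsilon=\lambda_r^\varepsilon\mathbb ES_r$. Assume that $A\rho\le c$ and that the set of bottlenecks $J=\{l:(A\rho)_l=c_l\}$ is nonempty. Let $B$ consist of the rows of $A$ indexed by $J$, and assume
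$$(c_J-B\rho^\varepsilon)/\varepsilon\to\theta\in\mathbb R^J.$$

Set
$$\Gamma=B\,\mathrm{diag}(D_r/\kappa_r)B^{\mathsf T},\qquad \mathcal V=\operatorname{range}B=\operatorname{range}\Gamma,\qquad \mathcal C=\Gamma\mathbb R_+^J.$$
Both $c_J$ and $\theta$ lie in $\mathcal V$, and $\Gamma$ is invertible on $\mathcal V$. Give $\mathcal V$ the inner product $\langle w,w'\rangle=w\cdot\Gamma^{-1}w'$, with norm $\|\cdot\|$. Let $U=\mathrm{diag}(\kappa)^{-1}B^{\mathsf T}\Gamma^{-1}$. For $p\in\mathbb R^J$ and $w\in\mathcal V$,
$$\langle\Gamma p,w\rangle=p\cdot w,\qquad U\Gamma p=\mathrm{diag}(\kappa)^{-1}B^{\mathsf T}p. \tag{3}$$
In particular, the dual cone of $\mathcal C$ is $\mathcal V\cap\mathbb R_+^J$.

Let $\psi$ be a continuous path in $\mathcal V$ with $\psi(0)\in\mathcal C$. By Tanaka's theorem on normal reflection in convex sets [17], there is a unique continuous pair $(w,Y)$ such that
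$$w=\psi+Y\in\mathcal C,\qquad Y(0)=0,\qquad\text{each }Y_l\text{ is nondecreasing},\qquad\int\langle w,dY\rangle=0.$$
This *reflection* of $\psi$ depends continuously on $\psi$ for locally uniform convergence.

Let $X$ be a Brownian motion with drift $-\theta$ and covariance $2B\,\mathrm{diag}(D)B^{\mathsf T}$. Let $w^*$ be the reflection of $w^*(0)+X$, and let $q^*=Uw^*$.

We measure the distance from state space collapse by
$$\Delta(t)=\max_{l\notin J}p_l+\max_{r,k}\Big(\sup_{z\ge0}|Z_r(t,z)-q_rG_r(z)|+|W_r-D_rq_r|+|x_{rk}-\pi_{rk}\rho_rq_r|\Big).$$
All quantities are evaluated at time $t$, and an empty maximum is zero.

**Theorem 1 (diffusion limit).** *Start the network empty. Then $\varepsilon q(\cdot/\varepsilon^2)\Rightarrow q^*$ in the Skorokhod space, with $w^*(0)=0$. For every $T$,*
$$\sup_{t\le T}\varepsilon\Delta(t/\varepsilon^2)\to0\quad\text{in probability}. \tag{4}$$
*In particular, $(\varepsilon x_{rk}(\cdot/\varepsilon^2))_{r,k}\Rightarrow(\pi_{rk}\rho_rq_r^*)_{r,k}$.*

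**Theorem 2 (steady state and insensitivity).** *Suppose $\theta_l>0$ for all $l\in J$. Then the network is stable for small $\varepsilon$, and $w^*$ has a unique stationary law. Let $q^\infty$ have the corresponding law of $q^*$.*

*(a) Theorem 1 holds for the stationary network, with $w^*$ stationary. In particular $(\varepsilon x_{rk})\Rightarrow(\pi_{rk}\rho_rq_r^\infty)$, and all moments converge.*

*(b) Suppose all $\kappa_r=1$. Then $q^\infty$ has density*
$$\text{const}\cdot e^{-\theta\cdot p}\quad\text{at the point }q=B^{\mathsf T}p \tag{5}$$
*with respect to Lebesgue measure on the cone $B^{\mathsf T}\mathbb R_+^J$, taken in its linear span. If zone $r$ uses a bottleneck, the steady-state sojourn time $\chi_r$ of its users satisfies $\varepsilon\chi_r\Rightarrow S_rq_r^\infty$, with independent factors.*

Formula (5) is well defined because $\theta\in\mathcal V$. It involves neither the size distributions nor the mobility. Three special cases are worth recording.

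* If $B$ has full row rank, then $\varepsilon n\Rightarrow\mathrm{diag}(\rho)B^{\mathsf T}E$, where the $E_l$ are independent exponentials with rates $\theta_l$. This is the product form of [8].
* For any topology, if $\rho^\varepsilon=(1-\varepsilon)\rho$, then $\varepsilon|n|\Rightarrow\mathrm{Gamma}(\operatorname{rank}B,1)$. Indeed $\theta\cdot p=\rho\cdot q$, and the cone has dimension $\operatorname{rank}B$.
* In the network of [2], $(1-\text{load})\,x\Rightarrow E\pi$ with $E$ a standard exponential, for every size distribution of finite variance.

The last theorem concerns a fixed network. The weighted $\alpha$-fair allocation, for $\alpha>0$, is the feasible allocation satisfying (1) with $q_r=((A^{\mathsf T}p)_r/\kappa_r)^{1/\alpha}$; see [8].

**Theorem 3 (finite means only).** *Suppose that each zone has one cell, that $\mathbb ES_r<\infty$, and that $\varrho:=\max_l(A\rho)_l/c_l<1$. Then every weighted $\alpha$-fair network is stable. For $\alpha=1$, in steady state,*
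$$\mathbb E\sum_r\kappa_rn_r\le\Big(\sum_r\kappa_r\Big)\frac1{1-\varrho}\log\frac1{1-\varrho}.$$

For comparison, [12] proves stability of proportional fairness for phase-type sizes, and [14, 4] prove stability of the $\alpha$-fair fluid model. Whether (5) remains true for infinite variance is not settled here.

Throughout, $C$ denotes constants that depend only on the model, unless stated otherwise.

## 3. Regular intervals

User $i$ has arrival time $a_i$, departure time $d_i$, size $S_i$ and trajectory $\xi_i$. We continue the trajectory after $d_i$. For a user of zone $r$, put $h_{ik}(u)=\mathbf 1\{\xi_i(u)=k\}-\pi_{rk}$. Let
$$\underline\pi=\min_{r,k}\pi_{rk},\qquad C_0=1+2C_1\max_rK_r/\underline\pi,\qquad\omega(m)=32C_0\sum_r\lambda_r\mathbb E[S_r^2;S_r>m/2].$$
Note that $\omega(m)\to0$ as $m\to\infty$.

Let $0<\eta\le\underline\pi/4$. An interval $I$ is *$(b,\eta,\gamma)$-regular* if the following hold for all $r,k$ and all $s\le t$ in $I$ with $t-s\le b$.

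* **(R1)** For every $z\ge0$, the number of zone-$r$ arrivals in $(s,t]$ of size greater than $z$ is within $\eta b$ of $(t-s)g_r(z)$.
* **(R2)** For zone-$r$ users who arrived in $I$ by time $s$, we have $|\int_s^th_{ik}|\le\eta b$, and $|\int_s^th_{ik}h_{jk}|\le\eta b$ whenever $i\ne j$.
* **(R3)** $x_{rk}(t)\ge\pi_{rk}\min(Z_r(t,\eta),b)-\eta b$.
* **(R4)** For every $m\ge1$,
$$\sum_{i:\,a_i\in I}S_i\,\mathbf 1\{m<S_i\le b/\gamma,\ 0\le t-a_i\le C_0bS_i\}\le(\eta+\omega(m))b.$$

Subintervals of regular intervals are regular.

Suppose that $I$ is regular and $|n|\le b$ on $I$. Then a user who arrived in $I$ and is present at $t\in I$ satisfies
$$t-a_i\le C_0b\max(S_i,1). \tag{6}$$
To see this, suppose $t-a_i\ge b$ and choose a cell with $\mu_{rk}\ge1/K_r$. By (R2) the user has spent time at least $\underline\pi(t-a_i)/2$ in that cell. Its service rate there is at least $\mu_{rk}/q_r\ge1/(K_rC_1b)$.

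**Lemma 4.** *For each $\eta$ there are $\varepsilon_0,\gamma_0,C_\eta$ with the following property. Start the network empty at time $0$, and let $\varepsilon\le\varepsilon_0$ and $\gamma_0\le\gamma\le b$. A deterministic interval $I\subset[0,\infty)$ of length at most $b^2$ fails to be $(b,\eta,\gamma)$-regular with probability at most $C_\eta e^{-\gamma^{1/3}}$.*

*Proof.* In this proof $C$ may depend on $\eta$. We first show that each of (R1)–(R3) fails with probability at most $Ce^{-b/C}$.

*(R1).* Fix $s,t$ with $t-s\le2b$, and take $\lambda^\varepsilon$ close enough to $\lambda$. Poisson concentration and the Dvoretzky–Kiefer–Wolfowitz inequality give (R1) with $\eta/2$ in place of $\eta$, except with probability $Ce^{-b/C}$. Take a union bound over a grid whose mesh is a small multiple of $\eta b$, and use monotonicity in $s$ and $t$.

*(R2).* Condition on the arrival times. Both $\xi_i$ and $(\xi_i,\xi_j)$ are irreducible finite chains, and $h_{ik}$ and $h_{ik}h_{jk}$ have stationary mean zero. By the standard exponential bound for occupation times, each integral exceeds $\eta b/2$ in absolute value with probability at most $Ce^{-b/C}$, whatever the initial state. Take a union bound over a grid and over the pairs of users, whose expected number is $O(b^4)$.

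*(R3).* Choose $\tau$ large and $\tau'\in(0,1]$ small, so that from any initial cell a trajectory stays in cell $k$ throughout $[\tau,\tau+\tau']$ with probability at least $\pi_{rk}-\eta/4$. At each time $u\in\tau'\mathbb Z$, select $N=\min(Z_r(u,\eta),\lfloor b\rfloor)$ users with residual size greater than $\eta$. The network is taken to be empty at negative times.

Given the past, the future trajectories of these users are independent. By Hoeffding's inequality, except with probability $e^{-b/C}$, at least $\pi_{rk}N-\eta b/2$ of the trajectories stay in cell $k$ throughout $[u+\tau,u+\tau+\tau']$. At most $C$ of the selected users can have left by then, because the total service rate is bounded. Except with probability $Ce^{-b/C}$, at most $\eta b/4$ users arrive in $[u,u+\tau+\tau']$, and then $Z_r(t,\eta)\le Z_r(u,\eta)+\eta b/4$ on that interval. A union bound over $u$ proves the claim.

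*(R4).* For $j\ge1$, let $\nu_j$ be the total arrival rate of users with size in $(2^{j-1},2^j]$, and put $\gamma_j=b2^{-j}$. Only classes with $\gamma_j>\gamma/2$ matter. Cover $I$ by at most $2\gamma_j$ blocks of length $C_0b2^j$.

The number of class-$j$ arrivals in a block is Poisson with mean $m_j=C_0b2^j\nu_j$. It exceeds $2m_j+\sqrt{\gamma_j}$ with probability at most $e^{-\sqrt{\gamma_j}}$. The probability that this happens for some class and some block is at most
$$\sum_j2\gamma_je^{-\sqrt{\gamma_j}}\le Ce^{-\gamma^{1/3}}.$$
Otherwise, since only two blocks are relevant at any time, class $j$ contributes at most
$$2\cdot2^j(2m_j+\sqrt{\gamma_j})=b\,(4C_04^j\nu_j+2\gamma_j^{-1/2})$$
to the sum in (R4). Summing over the classes with $2^j>m$, and using $\lambda^\varepsilon\le2\lambda$, gives at most $b(\omega(m)+10\gamma^{-1/2})$. ∎

## 4. Pathwise state space collapse

The next proposition is deterministic. It allows a small exceptional set $\mathcal X$ of users. Let $W^\circ$ be the workload of the users outside $\mathcal X$, and let $\Delta^\circ$ be $\Delta$ with $W$ replaced by $W^\circ$. All other quantities still count every user.

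**Proposition 5.** *For every $\delta>0$, the following holds for all sufficiently small $\eta$, all $b\ge1/\eta$ and all $\gamma$. Let $I=[t_0,t_1]$ be $(b,\eta,\gamma)$-regular, with $|n|\le b$ on $I$. Let $t_*\in I$, and assume that*

1. *either $t_*\le t_1-2b/\eta$, or the network is empty at $t_*$;*
2. *$|\mathcal X|\le\eta b$, and every user outside $\mathcal X$ who is present at some time in $[t_*,t_1]$ arrived in $I$ and has size at most $b/\gamma$.*

*Then $\Delta^\circ(t_1)\le\delta b$.*

*Proof.* The notation $o(\cdot)$ refers to $\eta\to0$, uniformly over everything allowed by the hypotheses. Put $\zeta=\eta^{1/5}$ and $I'=[\max(t_*,t_1-b/\eta),t_1]$.

Fix a zone $r$. For $t\in[t_*,t_1]$, let
$$\tau(t)=\sup\big(\{t_*\}\cup\{u\in[t_*,t]:n_r(u)\le\zeta b\}\big).$$
On $(\tau(t),t]$ we have $\zeta b/C_1\le q_r\le C_1b$. For $u$ in this interval, define the nominal attained service
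$$v(u,t)=\int_u^t\frac{ds}{q_r(s)}.$$
Define the *price history* $f_{r,t}:[0,\infty)\to[0,C_1b]$ by
$$f_{r,t}(v(u,t))=q_r(u)\quad\text{for }\tau(t)<u\le t,$$
and by $f_{r,t}=0$ elsewhere. Set
$$\tilde Z_r(t,z)=\int_0^\infty g_r(z+y)f_{r,t}(y)\,dy=\int_{\tau(t)}^tg_r(z+v(u,t))\,du,\qquad\tilde W_r(t)=\int_0^\infty G_rf_{r,t}.$$

**Step 1: the price history determines the state.** We claim that, for $t\in I'$,
$$\sup_z|Z_r(t,z)-\tilde Z_r(t,z)|=o(b),\qquad|W_r^\circ(t)-\tilde W_r(t)|=o(b). \tag{7}$$
In this step we drop the index $r$. Fix $m\ge1$, and put $H=2C_0m$ and $\sigma=\max(\tau(t),t-Hb)$. We may assume $H<1/\eta$. Constants $C_m$ may depend on $m$.

*Users who arrived by time $\sigma$.* If $\sigma>t-Hb$, hypothesis 1 and the definition of $\tau(t)$ give $n(\sigma)\le\zeta b+1$. If $\sigma=t-Hb$, then by (6) any such user outside $\mathcal X$ who is still present at $t$ has size greater than $m$, and is counted in (R4). In both cases these users contribute at most $\omega(m)b+o(b)$ to $Z(t,z)$. The times $u\le\sigma$ contribute at most $C_1bG(H/C_1)$ to $\tilde Z(t,z)$.

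*Averaging the mobility.* At most $C_mb$ users are present at some time in $(\sigma,t]$. For each of them let $\bar h_{ik}=h_{ik}\mathbf 1_{[a_i,d_i)}$. For distinct $i,j\notin\mathcal X$, (R2) gives $|\int_\sigma^t\bar h_{ik}\bar h_{jk}|\le C_m\eta b$. There are at most $C_m\eta b^2$ other pairs, and each integral is at most $Hb$. Hence, for any signs $s_i=\pm1$,
$$\int_\sigma^t\Big(\sum_is_i\bar h_{ik}\Big)^2du\le C_m\eta b^3. \tag{8}$$

We use (8) twice. First, $\sum_i\bar h_{ik}=x_k-\pi_kn$. So the set $O$ of times in $(\sigma,t]$ at which $\max_k|x_k-\pi_kn|>\zeta^2b$ has measure at most $C_m\eta b/\zeta^4=C_m\zeta b$. Second, choosing the signs suitably and applying Cauchy–Schwarz,
$$\sum_i\Big|\int_\sigma^t\frac{\bar h_{ik}}q\,du\Big|\le(C_m\eta b^3)^{1/2}\Big(\frac{C_m}{\zeta^2b}\Big)^{1/2}\le C_m\zeta b. \tag{9}$$

Outside $O$, user $i$ is served at rate
$$\frac1q\,\frac{\mu_{\xi_i}n}{x_{\xi_i}}=\frac1q\Big(1+\sum_k\frac{\mu_k}{\pi_k}h_{ik}+O(\zeta)\Big).$$
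On $O$, the true rates sum over the users present to at most $C$. So do the main terms on the right, because $n/q=\Lambda\le C$.

For a user arriving in $(\sigma,t]$, let $e_i$ be the service it has received by time $d_i\wedge t$, minus $v(a_i,d_i\wedge t)$. The last display, the bound on the measure of $O$, and (9) give $\sum_i|e_i|\le C_m\zeta b$. So all but $o(b)$ of these users have $|e_i|\le\sqrt\zeta$.

*Counting.* A user with $|e_i|\le\sqrt\zeta$ is counted in $Z(t,z)$ if $S_i>z+v(a_i,t)+\sqrt\zeta$, and only if $S_i>z+v(a_i,t)-\sqrt\zeta$. These thresholds are monotone in $a_i$. Cut $(\sigma,t]$ into pieces of length $\sqrt\eta\,b$, and apply (R1) on each piece to the extreme values of the threshold. The two counts are then
$$\int_\sigma^tg\big(z+v(u,t)\pm\sqrt\zeta\big)\,du+O(C_m\sqrt\eta\,b),$$
where $g=\lambda$ on $(-\infty,0)$. Removing the shift $\pm\sqrt\zeta$ changes the integral by at most
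$$C_1b\int_{\mathbb R}|g(y+\sqrt\zeta)-g(y)|\,dy=C_1b\lambda\sqrt\zeta.$$
Letting $\eta\to0$ and then $m\to\infty$ proves the first part of (7).

For the second part, integrate the first over $z\in[0,m]$. Omitting $\mathcal X$ changes this integral by at most $m\eta b$. The range $z>m$ contributes at most $(\eta+\omega(m))b$ to $W^\circ$, by (6) and (R4). It contributes at most $C_1b\int_m^\infty G$ to $\tilde W$. This proves (7).

**Step 2: a Lyapunov functional.** Define
$$\Psi_r(t)=\int_0^\infty G_rf_{r,t}^2=\int_{\tau(t)}^tG_r(v(u,t))\,q_r(u)\,du,\qquad V_r(t)=\int_0^\infty g_r\,(f_{r,t}-q_r(t))^2.$$
While $n_r>\zeta b$, the time $\tau(t)$ is constant and $\Psi_r$ is Lipschitz. Differentiating the second expression for $\Psi_r$ gives, almost everywhere,
$$\Psi_r'=\rho_rq_r-\frac1{q_r}\int_0^\infty g_rf_{r,t}^2=2\big(\rho_rq_r-\tilde Z_r(t,0)\big)-\frac{V_r}{q_r}.$$
While $n_r\le\zeta b$, we have $\Psi_r=\tilde Z_r=0$ and $V_r=\rho_rq_r^2$. So in both cases
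$$\Psi_r'\le2\big(\rho_rq_r-\tilde Z_r(t,0)\big)-\frac{V_r}{C_1b}.$$
The function $\Psi_r$ has finitely many jumps, all downward.

By (1), $\sum_r\kappa_r(\rho_rq_r-n_r)=-p\cdot(c-A\rho)$. Thus, by (7), $\Psi=\sum_r\kappa_r\Psi_r$ satisfies on $I'$
$$\Psi'\le-\mathcal D+o(b),\qquad\text{where }\mathcal D=2p\cdot(c-A\rho)+\sum_r\frac{\kappa_rV_r}{C_1b}\ge0. \tag{10}$$
Also $0\le\Psi\le Cb^2$.

**Step 3: the price history is nearly constant.** For $w\in\mathcal V$, let
$$\Phi(w)=\max_{\hat p\in\mathbb R_+^J}\,(2\hat p\cdot w-\hat p\cdot\Gamma\hat p).$$
This function is nondecreasing for the coordinatewise order. By (3), it is the squared norm of the projection of $w$ on $\mathcal C$, so $\sqrt\Phi$ is Lipschitz. Expanding the square and using (7),
$$\mathcal E(t):=\min_{\hat p\in\mathbb R_+^J}\sum_r\kappa_r\int_0^\infty G_r\Big(f_{r,t}-\frac{(B^{\mathsf T}\hat p)_r}{\kappa_r}\Big)^2=\Psi-\Phi(B\tilde W)=\Psi-\Phi(BW^\circ)+o(b^2). \tag{11}$$

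Fix $T\ge1$, and let $t'\in I'$ with $t_1-t'\le Tb$. Integrate (R1) over $z\in[0,m]$, and let $\eta\to0$ and then $m\to\infty$. This shows that users outside $\mathcal X$ bring work at least $\rho_r(t_1-t')-o(b)$ to zone $r$ during $(t',t_1]$. Since $B\Lambda\le c_J=B\rho$, we get
$$BW^\circ(t_1)\ge BW^\circ(t')-o(b)\,c_J.$$
Together with (10) and (11), this yields
$$\mathcal E(t_1)\le\mathcal E(t')+o(b^2). \tag{12}$$

If $t_1-Tb<t_*$, then for small $\eta$ the network is empty at $t_*$. We take $t'=t_*$, for which $\mathcal E(t')=0$.

Otherwise, (10) provides a time $t'\in[t_1-Tb,t_1]$ with $\mathcal D(t')\le Cb/T$, once $\eta$ is small. At that time $V_r\le Cb^2/T$, and $p_l\le Cb/T$ for $l\notin J$. Taking $\hat p=p_J(t')$ in (11) gives
$$\mathcal E(t')\le C\sum_r\Big(\sqrt T\,V_r(t')+b^2\int_{\{G_r>\sqrt Tg_r\}}G_r\Big)+\frac{Cb^2}{T^2}.$$
The function $G_r$ is integrable, and $g_r>0$ wherever $G_r>0$. So the right side is at most $b^2$ times a quantity that vanishes as $T\to\infty$. By (12), $\mathcal E(t_1)=o(b^2)$.

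**Step 4: conclusion.** All quantities are now taken at time $t_1$. Let $\hat p$ attain the minimum in (11), extended by zero outside $J$. Put $\hat q_r=(A^{\mathsf T}\hat p)_r/\kappa_r$. Then
$$\hat q_r\le Cb,\qquad\int G_r|f_{r,t_1}-\hat q_r|=o(b).$$
Since $G_r>0$ wherever $g_r>0$, the same splitting as in Step 3 gives $\int g_r|f_{r,t_1}-\hat q_r|=o(b)$. Using $g_r(z+y)\le g_r(y)$ and (7),
$$\sup_z|Z_r(t_1,z)-\hat q_rG_r(z)|=o(b),\qquad W_r^\circ=D_r\hat q_r+o(b).$$
In particular $n_r=\rho_r\hat q_r+o(b)$. By (R3), $x_{rk}\ge\pi_{rk}\rho_r\hat q_r-o(b)$ for every $k$. Since $\sum_kx_{rk}=n_r$, it follows that $x_{rk}=\pi_{rk}\rho_r\hat q_r+o(b)$.

It remains to compare $\hat q$ with $q$. By (1),
$$\sum_r\kappa_r(q_r-\hat q_r)(\Lambda_r-\rho_r)=p\cdot(c-A\rho)+\hat p\cdot(c-A\Lambda)\ge p\cdot(c-A\rho).$$
Also, since $n_r=\Lambda_rq_r$,
$$\rho_r(q_r-\hat q_r)=-q_r(\Lambda_r-\rho_r)+o(b). \tag{13}$$
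Substituting (13) gives
$$p\cdot(c-A\rho)+\sum_r\frac{\kappa_r}{\rho_r}\,q_r(\Lambda_r-\rho_r)^2=o(b).$$
Hence $p_l=o(b)$ for $l\notin J$. As $q_r\le C_1b$, we also get $q_r|\Lambda_r-\rho_r|=o(b)$. By (13), $q_r=\hat q_r+o(b)$. Therefore $\Delta^\circ(t_1)=o(b)$. ∎

We record the consequences of collapse that are used below. Suppose that $\Delta^\circ\le a$ for some $a>0$, and let $w=BW^\circ$. By (1), (3) and the definition of $\Delta^\circ$, there is a constant $C_2$ such that
$$|w-\Gamma p_J|+|q-Uw|\le C_2a, \tag{14}$$
and, for $l\in J$,
$$p_l>C_2a\ \Longrightarrow\ (A\Lambda)_l=c_l,\ \text{ and }\ x_{rk}\ge a\text{ for all }r,k\text{ with }A_{lr}>0. \tag{15}$$
In the situation of (15), no capacity of link $l$ is left unallocated or wasted.

## 5. Proof of Theorem 1

Put $w^\varepsilon(t)=\varepsilon BW(t/\varepsilon^2)$ and $P^\varepsilon(t)=\varepsilon p_J(t/\varepsilon^2)$. Then
$$w^\varepsilon=w^\varepsilon(0)+X^\varepsilon+Y^\varepsilon.$$
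Here $X^\varepsilon_l$ is the scaled work that has arrived for link $l$, minus its scaled cumulative capacity. The process $Y^\varepsilon_l$ is the scaled capacity left unallocated or wasted. Both $X^\varepsilon$ and $Y^\varepsilon$ take values in $\mathcal V$, and each $Y_l^\varepsilon$ is continuous and nondecreasing.

By Donsker's theorem, $X^\varepsilon\Rightarrow X$. Let $\tilde X^\varepsilon$ be the linear interpolation of $X^\varepsilon$ on the grid $\varepsilon^2\mathbb Z$. Then $X^\varepsilon-\tilde X^\varepsilon\to0$ locally uniformly in probability. Let $(\tilde w^\varepsilon,\tilde Y^\varepsilon)$ be the reflection of $\Gamma P^\varepsilon(0)+\tilde X^\varepsilon$.

Suppose that $\varepsilon\Delta(\cdot/\varepsilon^2)\le\delta$ and $|X^\varepsilon-\tilde X^\varepsilon|\le\delta$ on $[0,t]$. By (14),
$$N:=Y^\varepsilon-\tilde Y^\varepsilon=\Gamma P^\varepsilon-\tilde w^\varepsilon+O(\delta).$$
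By (3), (15) and the definition of reflection,
$$\langle\Gamma P^\varepsilon-\tilde w^\varepsilon,dN\rangle\le P^\varepsilon\cdot dY^\varepsilon\le C_2\delta\,d|Y^\varepsilon|.$$
Integrating $d\|N\|^2=2\langle N,dN\rangle$ gives
$$\|N\|^2\le C\delta(|Y^\varepsilon|+|\tilde Y^\varepsilon|)\le C\delta(\|N\|+|\tilde Y^\varepsilon|).$$
Using (14) again,
$$\sup_{u\le t}|\varepsilon q(u/\varepsilon^2)-U\tilde w^\varepsilon(u)|\le C\delta+C\big(\delta|\tilde Y^\varepsilon(t)|\big)^{1/2}. \tag{16}$$

Now start the network empty. By continuity of reflection, $\tilde w^\varepsilon\Rightarrow w^*$, and $\tilde Y^\varepsilon(T)$ is tight. Fix $K\ge\sqrt T$, put $b=K/\varepsilon$, and let $\sigma$ be the first time at which $|n|>b-1$.

For fixed $\gamma$, the probability that a user of size greater than $b/\gamma$ arrives in $[0,b^2]$ tends to zero, because $\mathbb ES_r^2<\infty$. Apply Lemma 4, and then Proposition 5 with $t_0=t_*=0$ and $\mathcal X=\emptyset$. Letting $\varepsilon\to0$ and then $\gamma\to\infty$, we find that $\varepsilon\Delta\to0$ in probability, uniformly on $[0,\sigma\wedge T/\varepsilon^2]$.

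By (2) and (16),
$$\limsup_{\varepsilon\to0}\mathbb P(\sigma\le T/\varepsilon^2)\le\mathbb P\Big(C\sup_{t\le T}|w^*(t)|\ge K-1\Big).$$
The right side vanishes as $K\to\infty$. This proves (4), and (16) then gives the convergence to $q^*$. ∎

## 6. A bound uniform in time

In this section and the next, $\theta_l>0$ for all $l\in J$. Start the network empty at time $0$, fix $t\ge0$, and write $I_b=[(t-b^2)^+,t]$.

**Proposition 6.** *There are $\varepsilon_0,K_0,C$, independent of $t$, such that the following hold for $\varepsilon\le\varepsilon_0$ and $b\ge K_0/\varepsilon$.*

*(a) $\mathbb P(\sup_{I_b}|n|>b)\le C\exp(-(\varepsilon b)^{1/12})$.*

*(b) The probability that some user who arrived before $I_b$ is present at time $(t-b^2/2)^+$ is at most*
$$C\exp(-(\varepsilon b)^{1/12})+C\sum_r\mathbb E[S_r^2;S_r\ge b/(4C_0)].$$

*Proof.* Parameters are chosen in the following order. First $T\ge1$ is large and $\delta\le1$ is small, as specified at the end of the proof. Then $\eta$ is given by Proposition 5. Finally $\varepsilon_0$ is small and $K_0$ is large.

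**Good events.** For $b\ge K_0/\varepsilon$, put $\gamma=(\varepsilon b)^{1/4}$. Let $\mathcal O_b$ be the set of users who, for some $b'=2^ib$ with $i\ge1$, arrive in $I_{b'}$ and have size at least $b'/(8C_0)$. Summing a geometric series,
$$\mathbb E|\mathcal O_b|\le C\sum_r\mathbb E[S_r^2;S_r\ge b/(4C_0)]. \tag{17}$$

Let $\mathcal X_b$ consist of $\mathcal O_b$ and the users who arrive in $I_b$ with size greater than $b/\gamma$. Then $|\mathcal X_b|$ is Poisson with mean at most $C\gamma^2$. Since $\gamma>4C_0$, an arrival in $I_b$ lies outside $\mathcal X_b$ exactly when its size is at most $b/\gamma$.

Put $\rho_r^\circ=\lambda_r^\varepsilon\mathbb E[S_r;S_r\le b/\gamma]$. Let $\mathcal A(u)$ be the vector of work brought by time $u$ by users of size at most $b/\gamma$, and let $M(u)=B(\mathcal A(u)-\rho^\circ u)$. Let $E_b$ be the event that

* $I_b$ is $(b,\eta,\gamma)$-regular;
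* $|\mathcal X_b|\le\gamma^3$;
* $|M(u)-M(s)|\le\delta b$ for all $s,u\in I_b$ with $|u-s|\le Tb/\varepsilon$.

To estimate the last condition, cover $I_b$ by at most $2\gamma^4$ blocks of length $Tb/\varepsilon$. On each block the martingale $M$ has variance at most $CTb^2/\gamma^4$ and jumps at most $Cb/\gamma$. By Bernstein's maximal inequality, the condition fails with probability exponentially small in $\gamma$. So does the second condition, by the Poisson tail bound. With Lemma 4, we obtain
$$\mathbb P\Big(\bigcup_{i\ge0}E_{2^ib}^c\Big)\le C'\exp(-(\varepsilon b)^{1/12}), \tag{18}$$
where $C'$ depends on $T,\delta,\eta$.

**Claim.** *Suppose that, for every $b'=2^ib$ with $i\ge0$, the event $E_{b'}$ holds and $|n|\le b'$ on $I_{b'}$. Then*

*(i) every user who arrived before $I_b$ and is present at $t_*=(t-b^2/2)^+$ belongs to $\mathcal O_b$;*

*(ii) $|n|\le b/2$ on $I_{b/2}$.*

The claim implies the proposition. Only finitely many users arrive in $[0,t]$, so $|n|\le2^ib$ on $I_{2^ib}$ for all large $i$. On $\bigcap_iE_{2^ib}$, downward induction using (ii) extends this to all $i\ge0$. Then (a) follows from (18), and (b) from (i), (17) and (18).

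**Proof of (i).** Given such a user, choose $b'=2^ib$, with $i\ge1$, so that its arrival time $a$ satisfies $b'^2/4<t-a\le b'^2$. Its age at $t_*$ is at least $b'^2/8$. By (6), applied on $I_{b'}$, its size is at least $b'/(8C_0)$.

**Proof of (ii).** From here on, $C$ does not depend on $T$ or $\delta$. We have $\gamma^3\le\varepsilon b\le\eta b$ and $b^2/6\ge2b/\eta$. By (i), Proposition 5 applies with $\mathcal X=\mathcal X_b$. It gives $\Delta^\circ\le\delta b$ on $[(t-b^2/3)^+,t]$.

Fix $t_1\in I_{b/2}$ and put $s=(t_1-Tb/\varepsilon)^+$. If $K_0\ge12T$, then $\Delta^\circ\le\delta b$ throughout $[s,t_1]$. On this interval let
$$\bar w(u)=BW^\circ(u)-M(u)+M(s).$$
By (14), $|\bar w-\Gamma p_J|\le C\delta b$, and hence $|\bar w|\le Cb$. The path $\bar w$ is absolutely continuous, with
$$\bar w'=-(c_J-B\rho^\circ)+y.$$
Here $y_l\ge0$ is the part of the capacity of link $l$ that is not serving users outside $\mathcal X_b$.

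We have $0\le\rho_r^\varepsilon-\rho_r^\circ\le C\gamma/b\le C\varepsilon$. So the entries of $c_J-B\rho^\circ$ lie in $[\varepsilon/C,C\varepsilon]$, and consequently
$$\int_s^{t_1}|y|\le CTb. \tag{19}$$

If $p_l>C_2\delta b$, then by (15) the only contribution to $y_l$ comes from users in $\mathcal X_b$. Each of those contributing is served at rate at most $C/(\delta b)$. Thus, for $K_0$ large,
$$y_l\le\frac{C\gamma^3}{\delta b}=\frac{C\varepsilon}{\delta\gamma}\le\delta\varepsilon.$$
It follows that $p_J\cdot y\le C\delta b(|y|+\varepsilon)$. By (3),
$$\frac d{du}\|\bar w\|^2\le2p_J\cdot\bar w'+C\delta b|\bar w'|\le-\frac\varepsilon C\|\bar w\|+C\delta b(|y|+\varepsilon). \tag{20}$$
By (19), the last term integrates over $[s,t_1]$ to at most $C\delta Tb^2$.

There is therefore a time $u\in[s,t_1]$ with $\|\bar w(u)\|\le Cb(1/T+\delta)$. If $t_1-s=Tb/\varepsilon$, this follows by integrating (20). Otherwise $s=0$ and $\bar w(0)=0$.

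Integrating (20) from $u$ to $t_1$ gives $\|\bar w(t_1)\|\le Cb(1/T+\sqrt{\delta T})$. By (2) and (14),
$$|n(t_1)|\le Cb\big(1/T+\sqrt{\delta T}\big).$$
Choose $T$, and then $\delta$, so that the right side is at most $b/2$. ∎

## 7. Proof of Theorem 2

**Stability.** Fix $\varepsilon\le\varepsilon_0$. By Proposition 6 and the fact that $b^2\mathbb P(S_r>b)\to0$, there is a $b$ with the following property. At every time, with probability at least $1/2$, there are at most $b$ users and all have size at most $b$.

From any such state the network empties within a fixed time with probability bounded below. It suffices that nobody arrives, and that every user moves to a cell with $\mu_{rk}>0$ and stays there. Hence the network is stable. Letting $t\to\infty$ in Proposition 6(a) gives, in steady state,
$$\mathbb P(\varepsilon|n|>K)\le Ce^{-K^{1/12}},\qquad K\ge K_0. \tag{21}$$

**Collapse in steady state.** Fix $T$ and $\delta$. Let $b=K/\varepsilon$, with $K\ge\max(K_0,\sqrt{3T})$. Let $\eta$ correspond to $\delta/K$ in Proposition 5, and take $t\ge b^2$.

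Exclude the two events in Proposition 6. Exclude also the event that $I_b$ is not $(b,\eta,\gamma)$-regular, and the event that a user of size greater than $b/\gamma$ arrives in $I_b$. Proposition 5, with $\mathcal X=\emptyset$, then gives $\varepsilon\Delta\le\delta$ on $[t-b^2/3,t]$.

The excluded probability vanishes when we let $t\to\infty$, $\varepsilon\to0$, $\gamma\to\infty$ and $K\to\infty$, in that order. So (4) holds for the stationary network.

By (21), $\Gamma P^\varepsilon(0)$ is tight, and it is independent of $\tilde X^\varepsilon$. Along any subsequence on which it converges in law, (16) gives $\varepsilon q(\cdot/\varepsilon^2)\Rightarrow Uw^*$. The limit is stationary, and so is $w^*$, because $U$ is injective on $\mathcal V$.

**Uniqueness of the stationary law.** Let $w$ and $w'$ be two stationary solutions driven by the same $X$, with initial values independent of $X$. Their distance $d(t)=\|w(t)-w'(t)\|$ is nonincreasing, since $\langle w-w',dY-dY'\rangle\le0$.

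For the noiseless input $X(t)=-\theta t$, (3) gives
$$d\|w\|^2=-2\langle\theta,w\rangle\,dt\le-\|w\|\,dt/C.$$
So noiseless solutions started in a bounded set are absorbed at $0$ within a bounded time.

Fix $a,K>0$. Brownian motion stays close to its mean on a bounded interval with positive probability. By continuity of reflection, there are therefore $t_0,c_0>0$ such that, with probability at least $c_0$, all solutions started in the ball of radius $K$ are within $a/2$ of $0$ at time $t_0$. Hence
$$c_0\,\mathbb P\big(d(t)>a,\ \|w(t)\|\le K,\ \|w'(t)\|\le K\big)\le\mathbb P\big(d(t)>a\ge d(t+t_0)\big).$$
The right side tends to zero as $t\to\infty$, because $d$ is monotone. Since $K$ is arbitrary, $d(t)\to0$ in probability, so the two stationary laws agree.

This proves the convergence in (a). The moments converge by (21).

**The density.** Suppose $\kappa\equiv1$. Then $X$ has covariance $2\Gamma$. So $X(t)=\sqrt2\,\beta(t)-\theta t$, where $\beta$ is a standard Brownian motion in $(\mathcal V,\langle\cdot,\cdot\rangle)$. It is classical that its normal reflection in the convex set $\mathcal C$ has invariant density proportional to $e^{-\langle\theta,w\rangle}$. For example, it is the limit as $j\to\infty$ of the penalized gradient diffusions [16], whose invariant densities are proportional to $\exp(-\langle\theta,w\rangle-j\operatorname{dist}(w,\mathcal C)^2)$.

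By (3), the injective linear map $U$ sends $\Gamma p$ to $B^{\mathsf T}p$, and $\langle\theta,\Gamma p\rangle=\theta\cdot p$. This gives (5).

**Sojourn times.** If zone $r$ uses a bottleneck, then $q_r^\infty>0$ almost surely, by (5). Consider the stationary network and fix $H$. By (a) and the continuity of $q^*$, the service rate in cell $k$ is
$$(1+o_{\mathbb P}(1))\,\frac{\mu_{rk}}{\pi_{rk}\,q_r(0)},$$
uniformly on $[0,1+H/\varepsilon]$. By the ergodic theorem, $\mu_{rk}/\pi_{rk}$ averages to $1$ along a user's trajectory. Since $H$ is arbitrary, each of the Poisson number of zone-$r$ users arriving in $[0,1]$ satisfies
$$\varepsilon(d_i-a_i)=S_i\,\varepsilon q_r(a_i-)+o_{\mathbb P}(1).$$
By Campbell's formula, the same holds for a typical arrival. Poisson arrivals see the stationary state, and $S_i$ is independent of that state. Hence $\varepsilon\chi_r\Rightarrow S_rq_r^\infty$. ∎

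## 8. Proof of Theorem 3

We use a function of the type introduced for the fluid model by Paganini, Tang, Ferragut and Andrew [14], and apply it directly to the stochastic network. Put
$$\varphi_r=\frac1{G_r+(1/\varrho-1)\rho_r},\qquad L_r(t)=\int_0^\infty Z_r(t,z)^{\alpha+1}\varphi_r(z)^\alpha\,dz.$$
The function $\varphi_r$ is bounded, with $\varphi_r(0)=\varrho/\rho_r$ and $\varphi_r'=g_r\varphi_r^2$ almost everywhere. Start the network empty. Then $\mathbb EL_r(t)<\infty$, because $\mathbb ES_r<\infty$. Write $u=Z_r\varphi_r$.

An arrival of size $S$ adds $\mathbf 1_{[0,S)}$ to $Z_r$. So arrivals increase $L_r$ at mean rate
$$\int g_r\varphi_r^\alpha\big((Z_r+1)^{\alpha+1}-Z_r^{\alpha+1}\big)=(\alpha+1)\int g_ru^\alpha+R_r,$$
where $R_r\le C(1+|n|)^{(\alpha-1)^+}$. For $\alpha=1$ we have exactly $R_r=\int g_r\varphi_r=\log\frac1{1-\varrho}$.

When $n_r>0$, service shifts $Z_r$ to the left at speed $1/q_r$. This decreases $L_r$ at rate
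$$\frac1{q_r}\Big(n_r^{\alpha+1}(\varrho/\rho_r)^\alpha+\alpha\int g_ru^{\alpha+1}\Big).$$
Young's inequality gives
$$(\alpha+1)u^\alpha-\frac{\alpha u^{\alpha+1}}{q_r}\le q_r^\alpha,\qquad\Lambda_r^{\alpha+1}(\varrho/\rho_r)^\alpha\ge(\alpha+1)\Lambda_r-\frac{\alpha\rho_r}\varrho.$$
Since $n_r=\Lambda_rq_r$, the drift of $L_r$ is at most
$$q_r^\alpha\big((1+\alpha/\varrho)\rho_r-(\alpha+1)\Lambda_r\big)+R_r.$$
This bound also holds when $n_r=0$.

Now use $\kappa_rq_r^\alpha=(A^{\mathsf T}p)_r$, $A\rho\le\varrho c$ and $p\cdot A\Lambda=p\cdot c$. The drift of $\sum_r\kappa_rL_r$ is at most $-(1-\varrho)\,p\cdot c+\sum_r\kappa_rR_r$. Therefore
$$(1-\varrho)\int_0^t\mathbb E[p\cdot c]\,ds\le\int_0^t\sum_r\kappa_r\,\mathbb ER_r\,ds. \tag{22}$$
Since $p\cdot c\ge|n|^\alpha/C$, the time averages of $\mathbb E|n|^\alpha$ are bounded.

The nonnegative quantity $\int_m^\infty Z_r(t,z)\,dz$ increases at mean rate $G_r(m)$ and decreases at rate $Z_r(t,m)/q_r$. Hence the time averages of $\mathbb E[Z_r(t,m)/q_r]$ are at most $G_r(m)$, which tends to zero as $m\to\infty$. Also, $q$ is bounded on each set $\{|n|\le K\}$.

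So there are $K$ and $m$ such that, for at least half of the time on average, there are at most $K$ users and all residual sizes are at most $m$. From such a state the network empties within a bounded time if nobody arrives. Hence it is stable.

For $\alpha=1$ we have $p\cdot c=\kappa\cdot n$, and the stated bound follows from (22) and Fatou's lemma. ∎
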